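\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathbb U}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}
\newcommand{\CX}{\mathcal X}
\newcommand{\CM}{\mathcal M}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CL}{\mathcal L}
\newcommand{\CD}{\mathcal D}
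\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[A local-global principle for partition regularity]{Ratios of irreducible quadratic forms and a local-global principle for partition regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all equations $ax^2+by^2=cz^2$ that have, in every finite coloring of $\N$, a solution with $x,y$ distinct and of the same color. They are those for which one of $ac$, $bc$, $(a+b)c$ is a square in $\Q_p$ for every prime $p$. This proves a conjecture of Frantzikinakis, Klurman and Moreira, whose remaining cases, such as $x^2+y^2=2z^2$, had been obtained only under an Elliott-type hypothesis. We prove a density version, and also treat non-diagonal forms. The main step is a recurrence theorem for the ratio of two irreducible binary quadratic forms. We average this ratio over a sparse random set of parameters on which the correlations of multiplicative functions can be estimated by Fourier analysis along lines.
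\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Partition regularity of pairs for quadratic forms}
Rado \cite{Ra} showed that for $a,b,c\in\N$ the equation $ax+by=cz$ has a monochromatic solution in every finite coloring of $\N$ exactly when $c\in\{a,b,a+b\}$. For $ax^2+by^2=cz^2$ the corresponding problem is open, and it includes the question of Erd\H os and Graham on Pythagorean triples. Frantzikinakis and Host \cite{FH13} studied the variant in which only $x$ and $y$ must share a color. Let
\[
P(x,y,z)=ax^2+by^2+cz^2+dxy+e_1xz+e_2yz
\]
have integer coefficients, and put
\[
\Delta_1:=e_1^2-4ac,\qquad \Delta_2:=e_2^2-4bc,\qquad \Delta_3:=(e_1+e_2)^2-4c(a+b+d).
\]

\begin{definition}
The equation $P=0$ is \emph{partition regular in $x,y$} if every finite coloring of $\N$ admits distinct $x,y\in\N$ of the same color with $P(x,y,z)=0$ for some $z\in\Z$. It is \emph{density regular in $x,y$} if such $x,y$ can be found in every set of positive upper density along a multiplicative F\o lner sequence.
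\end{definition}

Any finite set of values of $x/y$ can be excluded by refining the coloring or splitting the set. So one may require $z\ne0$, and $z\in\N$ when $e_1=e_2=0$.

The three squares theorem of \cite{FH13}, see also \cite{FH17}, gives regularity when $\Delta_1,\Delta_2,\Delta_3$ are all non-zero squares. Frantzikinakis, Klurman and Moreira removed the condition on $\Delta_3$ in \cite{FKM1}. In \cite{FKM2} they showed that it suffices for one of $\Delta_1,\Delta_2$ to be a square. They conjectured \cite[Conjecture~1]{FKM2} that $ax^2+by^2=cz^2$ is partition regular in $x,y$ whenever one of $ac$, $bc$, $(a+b)c$ is a square, and they derived the third case from an Elliott-type conjecture for two irreducible quadratic forms; see also the survey \cite{Fr}. Later work treats other rings \cite{DFKS}, special colorings \cite{AM,FM}, and longer patterns with at most one irreducible quadratic factor \cite{LMM}. To our knowledge, no case was known in which both $\Delta_1$ and $\Delta_2$ are non-squares. We prove the following.

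\begin{theorem}[Local-global principle]\label{T:main}
Let $P$ be non-singular, with $c\,\Delta_1\Delta_2\ne0$. The following are equivalent.
\begin{enumerate}
\item The equation $P=0$ is partition regular in $x,y$.
\item The equation $P=0$ is density regular in $x,y$.
\item For every prime $p$, at least one of $\Delta_1,\Delta_2,\Delta_3$ is a square, possibly zero, in $\Q_p$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:diag}
Let $a,b,c$ be non-zero integers. The equation $ax^2+by^2=cz^2$ is partition regular in $x,y$ if and only if, for every prime $p$, one of $ac$, $bc$, $(a+b)c$ is a square in $\Q_p$. In particular, Conjecture~1 of \cite{FKM2} holds.
\end{corollary}

Permuting the variables gives the next statement, which is conditional in \cite{FKM2}.

\begin{corollary}
If $a,b,c\in\N$ and $c\in\{a,b,a+b\}$, then $ax^2+by^2=cz^2$ is partition regular in each of the three pairs of variables.
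\end{corollary}

For instance, $x^2+y^2=2z^2$ is partition regular in $x,y$, which answers the remaining half of \cite[Problem~1]{FH13}. Corollary~\ref{C:diag} also settles the three equations left undecided in \cite[Section~1.4]{FKM2}. The equation $x^2+17y^2=34z^2$ is partition regular in $x,y$, although none of $ac$, $bc$, $(a+b)c$ is a perfect square. The equations $8x^2+3y^2=66z^2$ and $5x^2+7y^2=105z^2$ are not: the criterion fails at $11$ and at $2$, respectively.

\subsection{Parametric form of the problem}
On the conic $P=0$, the function $x/y$ is a ratio of two binary quadratic forms. When one of them is reducible, we quote \cite{FKM2}. The rest of Theorem~\ref{T:main} follows from the next result, as we check in Appendix~\ref{A:conic}.

\begin{theorem}[Recurrence]\label{T:rec}
Let $P_1,P_2$ be irreducible, non-proportional binary quadratic forms over $\Q$, and let $R:=P_1/P_2$. Suppose that for every place $v$ of $\Q$ the function $R$ takes one of the values $0,1,\infty$ on $\PP^1(\Q_v)$. Let $(T_r)$ be a measure preserving action of $(\Q^+,\times)$ on a probability space with measure $\mu$. Then for every measurable set $A$ and $\ve>0$ there is a positive $r\in R(\PP^1(\Q))$, $r\neq1$, with
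\[
\mu(A\cap T_r^{-1}A)>\mu(A)^2-\ve .
\]
\end{theorem}

\subsection{From recurrence to multiplicative functions}
As in \cite{FH13}, the spectral theorem reduces the problem to averages of $f(r)$, where $f$ is completely multiplicative. As in \cite{FKM1,FKM2}, we treat aperiodic and pretentious $f$ separately. For pretentious $f$ we use their two ideas: a concentration estimate, and an average over highly divisible parameters.

The difficulty is the aperiodic case. If the parameters of $R$ range over a large box, one meets the Elliott-type conjecture of \cite{FKM2}. We use a different average. Let $D_j$ be the discriminant of $P_j$. An identity from the invariant theory of two quadratic forms gives values of $R$ of the shape
\[
r=R(s)\,\frac{x^2-D_1y^2}{(x+b)^2-D_2y'^2},
\]
where $s$ is a parameter, $y'=R(s)y$, the shift $b$ is determined by $s$ and $y$, and $x$ is free. Thus we have to correlate a function on one line in $\Q(\sqrt{D_1})$ with a function on one line in $\Q(\sqrt{D_2})$, and we can take Fourier transforms in $x$.

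We choose $y$ with many prime factors, so that each line is joined to many others. An application of the Cauchy--Schwarz inequality in the manner of K\'atai \cite{Ka} then leads to a matrix with entries $\e(\alpha(b_i-b_j))$. In Section~\ref{S:minor} we show that this matrix has small norm unless the frequency $\alpha$ lies on a major arc. This step holds for arbitrary functions, and it is the main new point. Graphs built from divisors also underlie Tao's work on two-point correlations \cite{Ta}, though the graph and the argument here are different.

\subsection{Decomposition of multiplicative functions on major arcs}
The admissible $y$ form a sparse set and the major arcs are wide. In Section~\ref{S:major} we show that on these arcs a multiplicative function can be replaced by a combination of characters of bounded total mass, with coefficients depending only on small prime factors. The proof combines a bilinear estimate in the spirit of Fouvry and Iwaniec \cite{FI} with the device of extracting two prime factors, which we take from the proof of Hal\'asz's theorem by Granville, Harper and Soundararajan \cite{GHS}. Section~\ref{S:aper} estimates the correlations of these characters, and Section~\ref{S:pret} treats pretentious functions.

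\subsection{Further directions}
Our argument does not answer the following known questions.

\begin{problem}
Does $x^2+y^2=z^2$, or $x^2+y^2=2z^2$, have a non-trivial monochromatic solution in every finite coloring of $\N$?
\end{problem}

\begin{problem}
Does the Liouville function of $(m^2+n^2)(m^2+2n^2)$ have mean zero over large boxes?
\end{problem}

For the first, the spectral reduction is unavailable. For the second, our parameters have density zero in a box. So we bypass the Elliott-type conjecture and do not prove it.

\subsection{Notation and quoted results}\label{SS:tools}
We write $\e(t):=e^{2\pi it}$, and $\norm t$ for the distance from $t$ to $\Z$. The compact group of characters of $\Q^+$ is $\CM$, and we set $f(-1)=1$ for $f\in\CM$.

For a quadratic field $K$ with ring of integers $\CO=\Z+\Z\vartheta$, we write $N$, $\Tr$ and a bar for norm, trace and conjugation, and $K_\infty:=K\otimes\R$. The \emph{height} of an element of $K$ is the largest numerator or denominator of its coordinates. For each unramified prime $p$ of the form $|N\pi|$ with $\pi\in\CO$, we fix one such $\pi$ whose two conjugates have size $\asymp\sqrt p$. A \emph{prime element} means one of these. The number of prime elements with $|N\pi|\in[A,2A)$ is $\asymp A/\log A$.

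Besides basic class field theory, we use four results.

\smallskip
\noindent\emph{The fundamental lemma} \cite[Chapter~6]{IK}. Consider a sieve of bounded dimension by the primes $p\le Y$, with local densities $g(p)$ bounded away from $1$, and let $D\ge Y$. There are upper and lower sieve weights $\lambda_d^\pm$, bounded by $1$ and supported on $d\le D$, such that $\sum_d\lambda^\pm_dg(d)=(1+O(e^{-\log D/\log Y}))\prod_{p\le Y}(1-g(p))$.

\smallskip
\noindent\emph{Hal\'asz's theorem for ideals} \cite[Theorem~6.1]{LR}. Let $g$ be multiplicative on the ideals of a number field, with $|g|\le1$. If $\sum_\fp(1-\operatorname{Re}g(\fp)N\fp^{-it})/N\fp=\infty$ for every real $t$, then $\sum_{N\fa\le x}g(\fa)=o(x)$.

\smallskip
\noindent\emph{Weil's bound} (see \cite{Wa}). If $g\in\mathbb F_p[t]$ has degree $4$ and $\chi$ is a non-trivial character of $(\mathbb F_p[t]/g)^*$, extended by zero, then $|\sum_{x\in\mathbb F_p}\chi(x-t)|\le3\sqrt p$.

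\smallskip
\noindent\emph{The large sieve for quadratic roots} \cite[Proposition~3]{BBDT}. If the integer $D$ is not a square, then
\begin{equation}\label{E:BBDT}
\sum_{U\le d\le2U}\ \sum_{\nu^2\equiv D\ (d)}\Bigl|\sum_{n\le M}a_n\e(\nu n/d)\Bigr|^2\ll_D(U+M)\sum_{n\le M}|a_n|^2 .
\end{equation}

\section{Proof of recurrence assuming two correlation estimates}\label{S:rec}

\subsection{An identity}
Let $K_j$ be the splitting field of $P_j$ and $\CO_j$ its ring of integers. We change variables linearly and multiply both forms by a common integer. We may then regard $P_1,P_2$ as integer valued forms on $\CO_1\cong\Z^2$, with $P_1=a_0N$ for some $a_0\in\Z$. Let $D_j$ be their discriminants, and put $\langle s,t\rangle_j:=P_j(s+t)-P_j(s)-P_j(t)$. There are an integral quadratic form $J$, the Jacobian, and an integer $\Theta$ such that
\begin{gather*}
4P_j(s)P_j(t)=\langle s,t\rangle_j^2-D_j\det(s,t)^2,\\
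P_2(s)\langle s,t\rangle_1-P_1(s)\langle s,t\rangle_2=J(s)\det(s,t),\\
J^2=D_1P_2^2+D_2P_1^2-2\Theta P_1P_2 .
\end{gather*}
These classical identities are $\mathrm{SL}_2$-covariant, so it suffices to check them at $s=(1,0)$. The number $\Theta^2-D_1D_2$ is four times the resultant of $P_1,P_2$, and hence is non-zero.

Given $s\ne0$ and rationals $x$ and $n\neq0$, put
\begin{equation}\label{E:edge}
\begin{gathered}
y:=nP_2(s),\qquad y':=nP_1(s),\qquad b:=-nJ(s),\\
\xi_1:=y\sqrt{D_1},\qquad \xi_2:=b+y'\sqrt{D_2},\qquad z_j:=x+\xi_j\in K_j .
\end{gathered}
\end{equation}
Define $t$ by $\det(s,t)=n$ and $P_2(s)\langle s,t\rangle_1=x$. The first two identities give $Nz_1=4P_2(s)^2P_1(s)P_1(t)$ and $Nz_2=4P_1(s)^2P_2(s)P_2(t)$. Therefore
\begin{equation}\label{E:r}
r:=R(s)\frac{Nz_1}{Nz_2}=R(t)\in R(\PP^1(\Q)).
\end{equation}
By the third identity, the resultant of $Nz_1$ and $Nz_2$, as polynomials in $x$, is $4(\Theta^2-D_1D_2)(yy')^2$. Thus
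\begin{equation}\label{E:sep}
\text{the discriminant of the quartic }Nz_1Nz_2\text{ is a fixed non-zero multiple of }(yy')^6 .
\end{equation}

Write $u(s):=s/\bar s$. Then $P_2/P_1=c_0+\Tr(c_1u)$ with $c_0\in\Q$ and $c_1\in K_1^*$. Taking $t=\sqrt{D_1}\,s$ in the second identity shows that $J/P_1$ is a non-zero rational multiple of $\Tr(c_1\sqrt{D_1}\,u)$. Expanding the traces, we find a constant $\kappa\in\Q^*$ such that, with $g_0:=c_0J/P_1$,
\begin{equation}\label{E:flux}
\frac{J(s)P_2(s')-J(s')P_2(s)}{P_1(s)P_1(s')}=\kappa\Tr\bigl(\sqrt{D_1}\,u(s)\ov{u(s')}\bigr)+g_0(s)-g_0(s').
\end{equation}

\subsection{A random value of $R$}\label{SS:random}
Fix a smooth probability density $V$ supported in $(1,2)$. The construction depends on three further choices:
\begin{itemize}
\item a compact convex polygon $\CT\subset K_{1,\infty}$, with non-empty interior, on which $P_1P_2\ne0$;
\item an integer $Q$, large in terms of $\CT$;
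\item an integer $k\ge2$.
\end{itemize}
These stay fixed while an integer $B$ tends to infinity. The notation $o(1)$ refers to this limit, and implied constants may depend on $\CT,Q,k$ unless we say otherwise. Put
\[
T:=\exp(B^{11.2}),\quad Z:=\exp(B^{11.5}),\quad X:=Z\exp(B^{12}),\quad \ell:=B^{11},\quad m:=\lceil\ell(\log B)^2\rceil .
\]
The pigeonhole principle provides two sets of prime elements of $\CO_1$. The set $\CP^*$ has at least $e^BB^{-4}$ elements, with $|N\pi|\in[e^B,2e^B)$ and $u(\pi)/u(\pi')=1+O(B^{-2})$ in $K_{1,\infty}$ for any two of them. The set $\mathcal G^*$ has at least $B^{80}$ elements, with $|N\pi|\in[B^{100},2B^{100})$ and $u(\pi)/u(\pi')=1+O(B^{-13})$. We make the following random choices, all uniform except the last.

\begin{enumerate}
\item[(a)] Choose a subset $\CP\subset\CP^*$ of size $\ell$. Put $\Pi:=\prod_{\pi\in\CP}|N\pi|$.
\item[(b)] Choose distinct $g_1,g_1',\dots,g_m,g_m'\in\mathcal G^*$. Put $\Gamma:=\prod_i|N(g_ig_i')|$.
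\item[(c)] Choose a list $\mathcal S$ of $B^3$ independent elements of the form $1+(i+j\vartheta)\prod_{p\le B^4}p$, where $E^2<i\le E^2+E$, $1\le j\le E$ and $E:=\lceil\exp(B^5)\rceil$. Put $\Sigma:=\prod_{\sigma\in\mathcal S}|N\sigma|$.
\item[(d)] Given these, choose independent copies $\lambda_l=\gamma_l\sigma_l\rho_l$, $1\le l\le k$, of $\lambda=\gamma\sigma\rho$. Here $\gamma=\prod_i(g_i\bar g_i')^{\epsilon_i}$ with $\epsilon\in\{0,1\}^m$, the element $\sigma$ is taken from $\mathcal S$, and $\rho=\pi_1\cdots\pi_B\bar\pi_{B+1}\cdots\bar\pi_{2B}$ with distinct $\pi_1,\dots,\pi_{2B}\in\CP$.
\item[(e)] Choose $\tau\in\CO_1\cap T\CT$. Put $s_l:=\tau\lambda_l$.
\item[(f)] Put $H_0:=Q\Pi(a_0\Gamma\Sigma N\tau)^k$ and $h_0:=X|R(\tau)|^k/(Q|H_0|)$. Choose an integer $h\in[h_0,2h_0]$.
\item[(g)] Choose $x\in\Z$ with probability proportional to $V(x/X)$.
\end{enumerate}
The factor $\rho$ carries almost all the size of the number $y$ below. The factors $\sigma$ and $\gamma$ are used in Lemmas~\ref{L:spec} and~\ref{L:kernel}, and $\tau$ makes $s_l$ typical at each fixed place. Put
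\[
y:=hH_0\prod_{l=1}^kR(s_l)^{-1},\qquad y_i:=yR(s_i),\qquad b_i:=-y\,\frac{J(s_i)}{P_2(s_i)} .
\]
We apply \eqref{E:edge} and \eqref{E:r} with $s:=s_1$ and $n:=y/P_2(s_1)$, so that $y'=y_1$ and $b=b_1$. Note that $y_i$ does not depend on $\lambda_i$.

Let $\CE$ be the event that the following hold.
\begin{enumerate}
\item[(E1)] The elements $\rho_1,\dots,\rho_k$ use disjoint subsets of $\CP$.
\item[(E2)] $\Sigma$ is coprime to $\Pi\Gamma$, and no member of $\mathcal S$ is divisible by a rational prime.
\item[(E3)] For every possible $\rho$ and every non-trivial additive character $\psi$ of $\CO_1/\bar\rho$, we have $|\E_{\sigma\in\mathcal S}\psi(u(\sigma))|\le B^{-1/4}$.
\end{enumerate}
On $\CE$ the number $n$ is an integer divisible by $Q$, so $z_j\in\CO_j$. Expectations and probabilities involving $y,y',b,z_j$ or $r$ are always restricted to $\CE$.

\begin{lemma}\label{L:basic}
For large $B$ the following hold.
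\begin{enumerate}
\item $\PP(\CE)=1-o(1)$. Also $u(\lambda)=1+o(1)$ in $K_{1,\infty}$, the heights of $\lambda,\Gamma,\Sigma$ are $T^{o(1)}$, $\Pi\ge X/Z$, and $h=Z^{1+o(1)}$.
\item $|y|\asymp|y'|\asymp X/Q$ and $|b|\ll X/Q$, with constants independent of $Q$ and $k$.
\item Each value of $y$, and each value of $y'$, has probability at most $Z^4/X$.
\item $\PP(p\mid yy')\ll p^{-1/4}+e^{-B/2}$ for all primes $p$. For fixed $p$, the variables $v_p(yy')$ are tight as $B\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The size estimates are immediate. Condition (E1) fails with probability $O(B^2/\ell)$. Condition (E2) fails with probability $\ll B^3(\ell e^{-B}+mB^{-100}+B^{-4})$.

For (E3), fix $\rho$ and $\psi$, and read $\psi(u(\sigma))$ as $0$ if $\sigma$ is not coprime to $N\rho$. A member of $\mathcal S$ is uniform modulo $N\rho$ up to an error $O(|N\rho|/E)$. If $\sigma$ is a uniform unit modulo $N\rho$, then $u(\sigma)$ is a uniform unit modulo $\bar\rho$. So $\psi(u(\sigma))$ has mean $O(e^{-B})$. By Hoeffding's inequality, the bound in (E3) fails with probability $O(\exp(-cB^{5/2}))$. There are only $\exp(O(B^2))$ pairs $(\rho,\psi)$.

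(2) This follows from $R(s_l)=(1+o(1))R(\tau)$ and the definition of $h_0$.

(3) The rationals $y/\Pi$ and $y'/\Pi$ have height at most $Z^{1+o(1)}$, so they take at most $Z^{2+o(1)}$ values. Each value of $\Pi$ has probability at most $(\ell/|\CP^*|)^\ell=Z^{1+o(1)}/X$.

(4) Apart from finitely many primes, a prime factor $p$ of $yy'$ divides $\Pi\Gamma\Sigma$, $h$, $N\tau$ or some $P_2(\tau\lambda_l)$. It divides $\Pi$ with probability at most $e^{-B/2}$. It divides $\Gamma$ only if $p\asymp B^{100}$, and then with probability at most $B^{-60}$. It divides $\Sigma$ only if $p>B^4$, and then with probability $\ll B^3(1/p+1/E)$. If $p\nmid\Pi\Gamma\Sigma$, the remaining numbers are non-zero polynomials modulo $p$ in $h$ or $\tau$, and each is divisible by $p$ with probability $\ll1/p+1/T$. A fixed $p$ does not divide $\Pi\Gamma\Sigma$, and $h,\tau$ equidistribute modulo every fixed power of $p$. This gives tightness.
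\end{proof}

Summing (4) over $L<p\ll X$, we get
\begin{equation}\label{E:generic}
\E\sum_{p>L,\ p\mid yy'}\frac1p\ll L^{-1/4}+o(1).
\end{equation}

\subsection{The two estimates}
For $f\in\CM$, let $F_j:=f\circ N$ on $K_j^*$. We call $F_j$ \emph{aperiodic} if
\[
\lim_{X\to\infty}X^{-2}\sum_{z\in\CO_j,\ z\equiv z_0\ (q)}F_j(z)\varphi(z/X)=0
\]
for all $q\in\N$, $z_0\in\CO_j$ and $\varphi\in C_c(K_{j,\infty}^*)$. Let $S_L$ consist of $\infty$ and the primes $p\le L$.

\begin{proposition}[Aperiodic functions]\label{P:aper}
There is a constant $C$, depending only on $P_1,P_2,V$, with the following property. If $F_1$ or $F_2$ is aperiodic and $\beta=\beta_B(\tau,s)$ is bounded by $1$, then
\[
\limsup_{B\to\infty}|\E\,\beta f(r)|\le Ck^{-1/2}.
\]
\end{proposition}

\begin{proposition}[Pretentious functions]\label{P:pret}
Suppose that neither $F_1$ nor $F_2$ is aperiodic. There are continuous unitary characters $f_v$ of $\Q_v^*$, almost all unramified and independent of $\CT,Q,k$, such that $f=\prod_vf_v$ on $\Q^*$ and
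\[
\lim_{L\to\infty}\limsup_{B\to\infty}\E\Bigl|f(r)-\zeta_L\prod_{v\in S_L}f_v(r)\Bigr|=0 .
\]
Here $\zeta_L$ has modulus $1$ and depends only on $B$, $L$ and the choices \textup{(a)--(d)}.
\end{proposition}

\subsection{Proof of Theorem~\ref{T:rec} assuming the two estimates}
Call a place $v$ \emph{split} if $P_1P_2$ has a zero in $\PP^1(\Q_v)$. Let $I$ be a large integer. For each $v\in S_I$ we choose a density $\omega_v\ge0$ of mean $1$. For $v=p$ it is a locally constant function on $\CO_1\otimes\Z_p$. For $v=\infty$ it is a continuous function on a polygon $\CT$ with $R(\CT)\subset(0,\infty)\setminus\{1\}$. Let $m_v$ be the image of this probability measure under $R$.

If $v$ is not split, then $R$ takes the value $1$ on $\PP^1(\Q_v)$. We arrange that $m_v$ is supported within distance $1/I$ of $1$.

If $v$ is split, then $R$ has a simple zero or pole, near which it is an analytic isomorphism. We arrange that $m_v$ is the normalized multiplicative Haar measure on $\{w:I'\le\pm v_p(w)<2I'\}$, or on $\{w>0:I'\le\pm\log w\le2I'\}$, for one choice of sign and some $I'\ge I$. Then $\int\chi\,dm_v\to0$ as $I\to\infty$, for every non-trivial character $\chi$ of $\Q_p^*$, respectively of $(0,\infty)$.

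Put
\[
\omega:=\omega_\infty(\tau/T)\prod_{p\le I}\omega_p(s),\qquad \Omega_I:=\prod_{v\in S_I}\sup\omega_v .
\]
The element $\lambda_1$ is a unit at each fixed prime, and $u(\lambda_1)\to1$. Hence $\E\,\omega\to1$, and under the weight $\omega$ the law of $R(s)$ in $\Q_v^*$ tends to $m_v$.

We have $z_j\equiv x\pmod Q$ and $|z_j-x|\ll X/Q$. So we can choose a factorial $Q$, independent of $k$, such that two things hold for large $B$. First, $r$ is always positive and different from $1$. Second, outside an event of probability $1/(I\Omega_I)$,
\begin{equation}\label{E:close}
|r/R(s)-1|_v\le1/I\qquad(v\in S_I).
\end{equation}
Finally, take $k:=\lceil(I\Omega_I)^2\rceil$ and define $c_{I,B}(f):=\E\,\omega f(r)$.

We claim that for each $f\in\CM$ there is $c(f)\in\{0,1\}$ with
\begin{equation}\label{E:limit}
\lim_{I\to\infty}\limsup_{B\to\infty}|c_{I,B}(f)-c(f)|=0 .
\end{equation}

If some $F_j$ is aperiodic, Proposition~\ref{P:aper} gives $\limsup_B|c_{I,B}(f)|\le C/I$. So $c(f)=0$. Otherwise, let $f_v$ be as in Proposition~\ref{P:pret}.

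Suppose that $f_v$ is trivial at every split place, where for $v=\infty$ we only consider $(0,\infty)$. At all but finitely many non-split primes, $f_p$ is unramified and $R$ takes only unit values. Thus $f(r)$ is the product of $f_v(r)$ over a fixed finite set of non-split places. By \eqref{E:close}, we get $c(f)=1$.

Suppose instead that $f_{v_0}$ is non-trivial at a split place $v_0\in S_I$. Let $L\ge I$, and set $\omega_v=1$ for $v\notin S_I$. Condition on (a)--(d). The variables $\omega_vf_v(r)$, $v\in S_L$, are then asymptotically independent. Indeed, outside an event of arbitrarily small probability, the variable at $p$ is determined by $(\tau,h,x)$ modulo a fixed power of $p$. The variable at $\infty$ is, up to $o(1)$, a continuous function of $(\tau/T,h/h_0,x/X)$. These data are asymptotically independent. Applying Proposition~\ref{P:pret} and letting $L\to\infty$, we obtain
\[
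\limsup_{B}|c_{I,B}(f)|\le\limsup_B\E\bigl|\E\bigl(\omega_{v_0}f_{v_0}(r)\mid\text{(a)--(d)}\bigr)\bigr| .
\]
By \eqref{E:close}, the right side differs from $|\int f_{v_0}\,dm_{v_0}|$ by a quantity that tends to $0$ as $I\to\infty$. So $c(f)=0$, and \eqref{E:limit} is proved. Clearly $c(1)=1$.

By the spectral theorem, $\mu(A\cap T_r^{-1}A)=\int_\CM f(r)\,d\mu_A(f)$ for a finite positive measure $\mu_A$. By the mean ergodic theorem, $\mu_A(\{1\})\ge\mu(A)^2$. The functions $c_{I,B}$ are bounded by $2$ for large $B$. So Fatou's lemma and \eqref{E:limit} give
\[
\liminf_{I\to\infty}\liminf_{B\to\infty}\E\,\omega\,\mu(A\cap T_r^{-1}A)\ge\int_\CM c\,d\mu_A\ge\mu(A)^2 .
\]
Since $\E\,\omega\to1$, some value of $r$ has the required property. \qed

\section{Fourier analysis along lines: the minor arcs}\label{S:minor}
For functions $\Phi,\Phi_j$ on $\CO_j$, and $\beta$ as in Proposition~\ref{P:aper}, put
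\[
\norm\Phi^2:=\E\,\frac1X\sum_{x\in\Z}|\Phi(x+\xi_j)|^2,\qquad
\Lambda(\Phi_1,\Phi_2):=\E\,\frac\beta X\sum_{x\in\Z}\Phi_1(x+\xi_1)\ov{\Phi_2(x+\xi_2)} .
\]
The major arcs of level $U$ are
\[
\fM(U):=\{\alpha\in\R/\Z:\ \norm{q\alpha}\le U/X\text{ for some }1\le q\le U\}.
\]
They have measure at most $2U^2/X$. Let $Z_0:=Z^4$. Let $\bP$ be the orthogonal projection that acts on each line $\xi+\Z$ as the Fourier multiplier $\one_{\fM(Z_0)}$.

\begin{proposition}\label{P:minor}
Uniformly in $\beta,\Phi_1,\Phi_2$,
\[
|\Lambda(\Phi_1,\Phi_2)-\Lambda(\bP\Phi_1,\bP\Phi_2)|\le(2k^{-1/2}+o(1))\norm{\Phi_1}\norm{\Phi_2}.
\]
\end{proposition}

In the next two lemmas we fix $\delta>0$ and choices (a)--(c) satisfying (E2) and (E3). We take $B$ large in terms of $\delta$.

\subsection{Counting large Fourier coefficients}
The random element $w:=\Pi\Sigma\,u(\sigma\rho)$ lies in $\CO_1$ and has size $O(\Pi\Sigma)$. For $\xi\in K_{1,\infty}/\CO_1$, put $\phi(\xi):=\E_{\sigma,\rho}\,\e(\Tr(\xi w))$.

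\begin{lemma}\label{L:spec}
The set $\{\xi:|\phi(\xi)|\ge\delta\}$ is covered by $\exp(O(\ell\log B))$ balls of radius $O(1/\Pi)$.
\end{lemma}

\begin{proof}
Approximate $\xi$ to within $O(1/(B\Pi\Sigma))$ by $\eta/(B\Pi\Sigma)$, with $\eta\in\CO_1/B\Pi\Sigma$. If $|\phi(\xi)|\ge\delta$, then the function
\[
\phi_\eta(\sigma,\rho):=\e\bigl(\Tr(\eta\,u(\sigma\rho))/B\bigr)
\]
has mean of modulus at least $\delta/2$. We count such $\eta$. There are $\exp(O(B^8))$ classes modulo $B\Sigma$. Fix one, and write $\eta=\eta_0+B\Sigma\theta$ with $\theta\in\CO_1/\Pi$.

Call $\theta,\theta'$ \emph{far} if at least $\ell(\log B)/B$ of the $2\ell$ prime ideals dividing $\Pi$ fail to divide $\theta-\theta'$. Suppose that they are far. At least half of these ideals have the form $(\pi)$ with $\pi\in\CP$, or at least half have the form $(\bar\pi)$. Hence
\[
\PP(\bar\rho\mid\theta-\theta')\le\Bigl(1-\frac{\log B}{2B}\Bigr)^B\le B^{-1/2}.
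\]
If $\bar\rho\nmid\theta-\theta'$, then $t\mapsto\e(\Tr((\theta-\theta')t\rho/\bar\rho))$ is a non-trivial character of $\CO_1/\bar\rho$. Its value at $t=\Sigma u(\sigma)$ is $\phi_\eta\ov{\phi_{\eta'}}$. Since $\Sigma$ is coprime to $\Pi$, condition (E3) gives $|\E\,\phi_\eta\ov{\phi_{\eta'}}|\le2B^{-1/4}$.

By the Cauchy--Schwarz inequality, at most $8/\delta^2$ such nearly orthogonal unit vectors can have mean of modulus at least $\delta/2$. Take a maximal pairwise far family. Every $\theta$ that we count is not far from one of its members. The number of elements that are not far from a given one is at most $(4\ell e^B)^{1+\ell(\log B)/B}=\exp(O(\ell\log B))$.
\end{proof}

\subsection{Locating the exceptional frequencies}
\begin{lemma}\label{L:kernel}
Let $\theta\in\R$. Suppose that the kernel
\[
\e\bigl(\theta\,\Pi\Sigma\Tr(\sqrt{D_1}\,u(\lambda)\ov{u(\lambda')})\bigr)
\]
has operator norm at least $\delta$ on $L^2$ of the law of $\lambda$. Then $\norm{c\theta}\ll1/\Pi$ for some $c\in\Q^*$ of height $Z^{o(1)}$.
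\end{lemma}

\begin{proof}
Write $\lambda=\gamma\sigma\rho$ and $\lambda'=\gamma'\sigma'\rho'$. We can fix $\gamma,\sigma',\rho'$ so that the kernel in the remaining variables $(\sigma,\rho)$ and $\gamma'$ still has norm at least $\delta$. This kernel is $\e(\Tr(\theta\,t\,\ov{u(\gamma')}\,w))$, where $t:=\sqrt{D_1}\,u(\gamma)\ov{u(\sigma'\rho')}$. Bounding the operator norm by the Schatten $4$-norm, we get
\[
\E_{\gamma',\gamma''}\bigl|\phi\bigl(\theta t(\ov{u(\gamma')}-\ov{u(\gamma'')})\bigr)\bigr|^2\ge\delta^4 .
\]
So for some $\gamma''$, the modulus is at least $\delta^2/2$ for at least $\delta^42^{m-1}$ values of $\gamma'$. This exceeds the number of balls given by Lemma~\ref{L:spec} for $\delta^2/2$. Hence two distinct values $\gamma'_1,\gamma'_2$ give points of the same ball, and
\[
\theta\,t\,\bigl(\ov{u(\gamma_1')}-\ov{u(\gamma_2')}\bigr)\in\CO_1+O(1/\Pi).
\]
The factor multiplying $\theta$ is a non-zero element of $K_1$ of height $Z^{o(1)}$. Let $c$ be one of its non-zero coordinates.
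\end{proof}

\subsection{Proof of Proposition~\ref{P:minor}}
By Plancherel's theorem, $\Lambda(\bP\Phi_1,\bP\Phi_2)=\Lambda(\Phi_1,\bP\Phi_2)$. So it suffices to bound $\Lambda(\Phi_1,\Phi_2)$ when $\bP\Phi_2=0$. For $\alpha\in[0,1)$ and $t\in\Z$, let
\[
\widehat\Phi(\alpha,t):=\sum_x\Phi_2(x+t\sqrt{D_2})\,\e(-\alpha x).
\]
Let $\CE_i\supset\CE$ be the event defined like $\CE$, but with $\rho_i$ omitted from (E1). On $\CE_i$, the number $y_i$ is an integer. Put
\[
G_i(\alpha):=\one_{\CE_i}\,\ov{\beta(\tau,s_i)}\,\e(\alpha b_i)\,\widehat\Phi(\alpha,y_i).
\]
In this proof the expectations are not restricted to $\CE$.

Both $y$ and $\CE$ are symmetric in $\lambda_1,\dots,\lambda_k$. So in $\Lambda$ we may replace $(s_1,y_1,b_1)$ by $(s_i,y_i,b_i)$ and average over $i$. The Cauchy--Schwarz inequality and Plancherel's theorem then give
\begin{equation}\label{E:CS}
|\Lambda(\Phi_1,\Phi_2)|^2\le\norm{\Phi_1}^2\,\frac1X\int_0^1\E\Bigl|\frac1k\sum_{i=1}^kG_i(\alpha)\Bigr|^2d\alpha .
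\end{equation}
Condition on everything except $\lambda_i$. If $\CE_i$ holds, then $\CE$ has conditional probability at least $1/2$. Therefore
\begin{equation}\label{E:diag}
\frac1X\int_0^1\E\,\one_{\CE_i}|\widehat\Phi(\alpha,y_i)|^2\,d\alpha\le2\norm{\Phi_2}^2 ,
\end{equation}
and the diagonal terms contribute at most $(2/k)\norm{\Phi_1}^2\norm{\Phi_2}^2$ to \eqref{E:CS}.

Now let $i\ne j$, and condition on everything except $\lambda_i,\lambda_j$. Put $H:=hH_0\prod_{l\ne i,j}R(s_l)^{-1}$. By \eqref{E:flux} and $u(\tau)\ov{u(\tau)}=1$,
\[
b_i-b_j=-H\Bigl(\kappa\Tr\bigl(\sqrt{D_1}\,u(\lambda_i)\ov{u(\lambda_j)}\bigr)+g_0(s_i)-g_0(s_j)\Bigr).
\]
Neither $y_i$ nor $\CE_i$ depends on $\lambda_i$. So the conditional mean of $G_i\ov{G_j}$ is a bilinear form with the kernel of Lemma~\ref{L:kernel}, for $\theta=-\alpha\kappa H/(\Pi\Sigma)$. It is evaluated at a function of $\lambda_i$ bounded by $\one_{\CE_j}|\widehat\Phi(\alpha,y_j)|$ and a function of $\lambda_j$ bounded by $\one_{\CE_i}|\widehat\Phi(\alpha,y_i)|$.

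Suppose that the kernel has norm at least $\delta$. Lemma~\ref{L:kernel} gives $\norm{\alpha q/q'}\ll1/\Pi$ for some positive integers $q,q'\le Z^{1+o(1)}$. Then $\norm{q\alpha}\le Z^{2+o(1)}/X$, so $\alpha\in\fM(Z_0)$ and $\widehat\Phi(\alpha,\cdot)=0$. By \eqref{E:diag}, the off-diagonal terms therefore contribute at most $2\delta\norm{\Phi_1}^2\norm{\Phi_2}^2$. As $\delta$ is arbitrary, the proof is complete. \qed

\section{A decomposition on the major arcs}\label{S:major}

\subsection{The statement}
In this section $K$ is one of the two fields, $F=f\circ N$, and $x,y$ denote the coordinates of $z=x+y\vartheta\in\CO$. The norm of Section~\ref{S:minor} has the form
\[
\norm\Phi^2=\frac1X\sum_{x,y}\varrho(y)|\Phi(x+y\vartheta)|^2,\qquad \sum_y\varrho(y)\le1,\qquad 0\le\varrho\le Z_0/X ,
\]
by Lemma~\ref{L:basic}(3). We use nothing else about $\varrho$. Put $Z_1:=Z_0^{20}$ and $Y:=Z_1^2$, so that $\log Y\ll(\log X)^{23/24}$.

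Fix a real $\varphi\in C_c^\infty(K_\infty^*)$ and write $\varphi_X(z):=\varphi(z/X)$. Fix a real $\varphi_0\in C_c^\infty(K_\infty^*)$ equal to $1$ on the support of $\varphi$, and a constant $C_0$ that is large in terms of $\varphi_0$. Let $\Omega$ be the set of points of $K_\infty$ whose two conjugates have modulus in $[C_0^{-1},C_0)$. It is a fundamental domain for a lattice in $K_\infty^*$, and we denote the compact quotient by $\T$. Implied constants in this section depend only on $K$ and these choices.

For $z\in\CO\setminus\{0\}$, let $\fa(z)$ be the part of the ideal $(z)$ that lies above the primes $p\le Y$. Fix uniformizers $\varpi_\fp$, and put
\[
\U:=\prod_{\fp\mid p\le Y}\CO_\fp^*,\qquad z^\circ:=\bigl(z\varpi_\fp^{-v_\fp(z)}\bigr)_\fp\in\U,\qquad \delta_Y:=\prod_{\fp\mid p\le Y}\Bigl(1-\frac1{N\fp}\Bigr).
\]
A character $\chi$ of $\G:=\U\times\T$ defines a completely multiplicative function $\chi(z):=\chi(z^\circ,z)$ of modulus $1$. Its \emph{modulus} $q(\chi)$ is the least $q\in\N$ such that $\chi|_\U$ is defined modulo $q$. Its \emph{frequency} is the size of the element $c\in K_\infty$ with $\chi|_\T(\exp w)=\e(\Tr cw)$. Let $\CX(U)$ be the set of characters whose modulus and frequency are at most $U$. It has $O(U^5)$ elements.

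\begin{theorem}\label{T:model}
There are functions $\theta_\chi$ on ideals, for $\chi\in\CX(Y)$, such that the function $M(z):=\sum_\chi\theta_\chi(\fa(z))\chi(z)$ has the following properties.
\begin{enumerate}
\item $\sum_\chi\sup_\fa|\theta_\chi(\fa)|\ll1$.
\item $\norm{\bP(\varphi_X(F-M))}=o(1)$.
\item Suppose that $F$ is aperiodic. Fix $L$, a character $\chi\in\CX(L)$, and an ideal $\fa_0$ lying above primes $p\le L$. Then $\sum_\fb\theta_\chi(\fa_0\fb)\,\delta_Y/N\fb=o(1)$, where $\fb$ runs over the ideals lying above primes in $(L,Y]$.
\end{enumerate}
\end{theorem}

\subsection{The coefficients}
For $i=1,2$, let $\CP_i$ be the set of prime elements with
\[
(\log X)^{0.96+i/100}<\log|N\pi|\le(\log X)^{0.97+i/100}.
\]
Their norms are $X^{o(1)}$ and exceed every fixed power of $Y$. Put
\[
\CL_i:=\sum_{\pi\in\CP_i}\frac1{|N\pi|}\asymp\log\log X,\qquad \nu_i(z):=\frac1{\CL_i}\sum_{\pi\in\CP_i}\one_{\pi\mid z},\qquad\nu:=\nu_1\nu_2 .
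\]
Call $\fa$ \emph{small} if $N\fa\le X^{1/100}$. We claim that, uniformly in $y$,
\begin{equation}\label{E:TK}
\frac1X\sum_{x}\one_{z\in X\Omega}\bigl(|\nu(z)-1|^2+\one_{\fa(z)\text{ is not small}}\bigr)=o(1).
\end{equation}
On a line, $\pi\mid z$ is one residue class for $x$ modulo $|N\pi|$. So the first term is handled by the Tur\'an--Kubilius computation, using the Chinese remainder theorem. For the second, let $v$ extend $v_p$ to $K$. Two values of $x$ with $v(z)>j-1$ are congruent modulo $p^j$. Hence
\begin{equation}\label{E:val}
\text{the mean of }v_p(Nz)\text{ on a line is }O\bigl(1/p+(\log X)/X\bigr).
\end{equation}
Thus $\log N\fa(z)$ has mean $O(\log Y)$, and Markov's inequality completes the proof of \eqref{E:TK}.

Normalize Lebesgue measure so that $\CO$ has covolume $1$. Put
\[
\varphi_1(z):=\frac{\varphi_0(z)}{|Nz|},\qquad m_\fa:=\frac{X^2\delta_Y}{N\fa}\int_\Omega\frac{dz}{|Nz|} .
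\]
Then $\sum_\fa m_\fa\ll X^2$. We regard $\varphi_0(z/X)$, $z\in X\Omega$, as a function $\varphi_0^X$ on $\T$ and on $\G$. For small $\fa$, define
\begin{align*}
\theta_\chi(\fa)&:=\frac1{m_\fa}\sum_{\fa(z)=\fa}F(z)\nu(z)\varphi_1(z/X)\ov{\chi(z)},\\
\epsilon_\chi(\fa)&:=\frac1{m_\fa}\sum_{\fa(z)=\fa}\nu(z)\varphi_1(z/X)\chi(z)-\int_\G\varphi_0^X\chi .
\end{align*}
Both are set equal to $0$ for the other ideals.

\begin{lemma}\label{L:coef}
We have $\sum_{\chi\in\CX(Y)}\sup_\fa|\theta_\chi(\fa)|\ll1$ and $\sum_{\chi\in\CX(Y^2)}\sup_\fa|\epsilon_\chi(\fa)|=o(1)$.
\end{lemma}

\begin{proof}
We first record two sieve estimates. Let $X'=X^{1-o(1)}$, and let $\mathcal R\subset K^*_\infty$ be a fixed region in which the moduli of both conjugates lie in a given compact interval. For small $\fa$ and $\chi\in\CX(Y^3)$,
\begin{equation}\label{E:FL}
\sum_{t\in X'\mathcal R,\ \fa(t)=\fa}\chi(t)=\frac{\delta_Y}{N\fa}\Bigl(\one_{\chi|_\U=1}\int_{X'\mathcal R}\chi|_\T+o(X'^2)\Bigr).
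\end{equation}
To see this, cut the region into squares of side $X'/Y^4$, and split $\fa$ into classes modulo $q(\chi)\fa$. On each class in which $t\fa^{-1}$ is coprime to $q(\chi)$, the residue of $t^\circ$ is constant, and all unit residues occur equally often. Then sift $N(t\fa^{-1})$ by the remaining primes $p\le Y$, using the fundamental lemma.

Next, let $A$ be a dyadic scale of $\CP_1$ or $\CP_2$. For all coefficients $a_\pi$,
\begin{equation}\label{E:LS}
\sum_{\chi\in\CX(Y^2)}\Bigl|\sum_{A\le|N\pi|<2A}a_\pi\chi(\pi)\Bigr|^2\ll\frac A{\log A}\sum_\pi|a_\pi|^2 .
\end{equation}
To prove this, replace $\chi(z)$ by $0$ when $z$ is not coprime to $q(\chi)$. It becomes a Dirichlet character modulo $q(\chi)$ times a character of $\T$. Pass to the dual inequality, and majorize the prime elements by a constant times
\[
\frac{\one_{\sqrt A\,\Omega}(z)}{|N(z/\sqrt A)|}\sum_{d\mid Nz}\lambda_d^+ ,
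\]
where $\lambda^+$ is an upper sieve of level $A^{1/100}$ for the primes up to $A^{1/200}$. Each diagonal term is $O(A/\log A)$. For $\chi\ne\chi'$, evaluate the sum for each $d$ in residue classes modulo $d\,q(\chi)q(\chi')$. The main term vanishes, by orthogonality on $\U$ or on $\T$. The errors total $O(A^{3/4})$. There are $A^{o(1)}$ characters, so \eqref{E:LS} follows.

Now expand $\nu$, writing $z=\pi_1\pi_2t$ with $\pi_i\in\CP_i$ and $\fa(t)=\fa(z)$. Restrict $|N\pi_i|$ to $[A_i,2A_i)$, and put $X':=X/\sqrt{A_1A_2}$. Only $t\in X'\mathcal R$ contribute, for a suitable $\mathcal R$. As $C_0$ is large, all such $t$ satisfy $\pi_1\pi_2t\in X\Omega$. On $X\Omega$ we have a Fourier expansion $\varphi_1(z/X)=\sum_\psi a_\psi\psi(z)$ in characters of $\T$, with rapidly decreasing coefficients. The contribution of this block to $\theta_\chi(\fa)$ is therefore
\[
\frac1{m_\fa\CL_1\CL_2}\sum_\psi a_\psi\,S_1(\psi\bar\chi)\,S_2(\psi\bar\chi)\,S_3(\psi\bar\chi;\fa),
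\]
where $S_1,S_2,S_3$ are the sums of $F\psi\bar\chi$ over $\pi_1$, $\pi_2$ and $t$.

By \eqref{E:FL} for the trivial character, $|S_3|\ll m_\fa/(A_1A_2)$ uniformly. By \eqref{E:LS} and the Cauchy--Schwarz inequality, $\sum_\chi|S_1S_2|\ll A_1A_2/(\log A_1\log A_2)$ for every $\psi$. Since $\sum_{A_i}1/\log A_i\ll\CL_i$, the first assertion follows.

For the second, repeat the computation with $F=1$, and insert \eqref{E:FL} for $S_3$ when $\psi$ has frequency at most $Y$. By the bound just used, the error terms and the remaining $\psi$ contribute $o(1)$ in total. After summing over $\psi$, the main terms are
\[
\frac{\one_{\chi|_\U=1}\,\delta_Y}{m_\fa N\fa\,\CL_1\CL_2}\sum_{\pi_1,\pi_2}\frac1{|N\pi_1N\pi_2|}\int\varphi_1(z/X)\,\chi|_\T(z)\,dz=\int_\G\varphi_0^X\chi .\qedhere
\]
\end{proof}

\subsection{A bilinear estimate}
\begin{lemma}\label{L:bilinear}
Let $\alpha\in\fM(Z_0)$. Let $c\in\ell^2(\Z)$ have Fourier transform vanishing on $\fM(Z_1)$, and put $W(z):=c(y)\e(\alpha x)\varphi_X(z)$. If $A$ is a dyadic scale of $\CP_1$ and $|a_1|,|a_2|\le1$, then
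\[
\sum_{A\le|N\pi|<2A}\ \sum_{t\in\CO}a_1(\pi)a_2(t)W(\pi t)\ll X^{3/2}Z_0^{-4}\norm c_2 .
\]
\end{lemma}

\begin{proof}
Only $O(X^2/A)$ values of $t$ contribute. So the square of the sum is
\[
\ll\frac{X^2}A\sum_{\pi,\pi'}\Bigl|\sum_tW(\pi t)\ov{W(\pi't)}\Bigr| .
\]
By Fourier inversion, the inner sum equals $\iint\hat c(\theta)\ov{\hat c(\theta')}S(\theta,\theta')\,d\theta\,d\theta'$, where
\[
S(\theta,\theta'):=\sum_t\varphi_X(\pi t)\varphi_X(\pi't)\,\e\bigl(\theta y(\pi t)-\theta'y(\pi't)+\alpha x((\pi-\pi')t)\bigr).
\]
Use $2|\hat c(\theta)\hat c(\theta')|\le|\hat c(\theta)|^2+|\hat c(\theta')|^2$ and symmetry. It then suffices to show that, for $\theta\notin\fM(Z_1)$,
\begin{equation}\label{E:Schur}
\sum_{\pi,\pi'}\int_0^1|S(\theta,\theta')|\,d\theta'\ll XAZ_0Z_1^{-1/2}.
\end{equation}

The linear form $t\mapsto y(\pi t)$ is given by a primitive vector $l_\pi\in\Z^2$ of length $\asymp\sqrt A$. Write the phase of $S$ as $(\zeta-\theta'l_{\pi'})\cdot t$, with $\zeta\in\R^2$. Poisson summation gives
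\[
|S|\ll\frac{X^2}A\sum_{j\in\Z^2}\Bigl(1+\frac X{\sqrt A}|\zeta-\theta'l_{\pi'}-j|\Bigr)^{-10}.
\]
Integrate in $\theta'$, grouping the $j$ according to $\det(j,l_{\pi'})$. Put $\Delta:=\det(l_\pi,l_{\pi'})$. Then $\det(\zeta,l_{\pi'})=\theta\Delta+\alpha n$ for an integer $n\ll A$, and we obtain
\[
\int_0^1|S|\,d\theta'\ll\frac XA\Bigl(1+\frac XA\norm{\theta\Delta+\alpha n}\Bigr)^{-1}.
\]
The pairs with $\norm{\theta\Delta+\alpha n}>Z_1^{1/2}A/X$ contribute acceptably to \eqref{E:Schur}. Choose $q\le Z_0$ with $\norm{q\alpha}\le Z_0/X$. The other pairs satisfy $\norm{q\theta\Delta}\le\eta$, where $\eta\asymp Z_0Z_1^{1/2}A/X$. Each value of $\Delta$ arises from $O(A)$ pairs. So it remains to show that there are $O(AZ_0Z_1^{-1/2})$ such $\Delta\ll A$.

Since $A\eta=o(1)$, all fractions $j/\Delta$ with $\Delta\neq0$ and $|q\theta\Delta-j|\le\eta$ are equal to a single reduced fraction $a'/q'$. Thus $\Delta=q'i$, with $|i|\ll A/q'$ and $|i|\,|qq'\theta-a'|\le\eta$. As $\theta\notin\fM(Z_1)$, either $qq'>Z_1$ or $|qq'\theta-a'|>Z_1/X$. In both cases $|i|\ll AZ_0Z_1^{-1/2}$.
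\end{proof}

\subsection{Proof of Theorem~\ref{T:model}}
Part (1) is contained in Lemma~\ref{L:coef}. By \eqref{E:TK}, the sum in part (3) is a constant times $X^{-2}\sum_zF(z)\varphi_1(z/X)\ov{\chi(z)}$, up to $o(1)$. Here $z$ runs over the elements whose part above the primes $p\le L$ is $\fa_0$. This condition, and the value of $\chi|_\U(z^\circ)$ under it, depend only on $z$ modulo a fixed integer. So the sum is $o(1)$ when $F$ is aperiodic.

For part (2), let $\Phi=\bP\Phi$ with $\norm\Phi\le1$. Put
\[
W(z):=X\varrho(y)\Phi(z)\varphi_X(z),\qquad \langle g,W\rangle:=X^{-2}\sum_zg(z)\ov{W(z)} .
\]
Then $|\langle g,W\rangle|\le\norm{\varphi_Xg}$. By duality, we must show that $\langle F-M,W\rangle=o(1)$, uniformly in $\Phi$.

\smallskip
\noindent\emph{Step 1: removing the minor arcs in $y$.}
We can write $W(z)=\varphi_X(z)\int_{\fM(Z_0)}c_\alpha(y)\e(\alpha x)\,d\alpha$. Since $\varrho\le Z_0/X$, we have $\int\norm{c_\alpha}_2^2\,d\alpha\le Z_0X^2$, and hence $\int\norm{c_\alpha}_2\,d\alpha\ll Z_0^{3/2}X^{1/2}$. Define
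\[
W^\sharp(z):=\varphi_X(z)\int_{\fM(Z_0)}\int_{\fM(Z_1)}\hat c_\alpha(\theta)\,\e(\alpha x+\theta y)\,d\theta\,d\alpha .
\]
Suppose that $g(z)=\nu(z)g'(z)\theta(\fa(z))$, where $g'$ is completely multiplicative of modulus $1$ and $|\theta|\le1$. Expanding $\nu_1$ writes $g$ as a sum of $O(\log X)$ bilinear expressions of the type in Lemma~\ref{L:bilinear}, with coefficients $O(\log X)$. Therefore
\begin{equation}\label{E:sharp}
\langle g,W\rangle=\langle g,W^\sharp\rangle+o(1).
\end{equation}

\smallskip
\noindent\emph{Step 2: expansion in characters.}
The double integral defining $W^\sharp$ has total mass $O(Z_1^2)$. Each exponential in it is a function of $z$ modulo an integer $q\le Z_0Z_1\le Y$, times a linear phase of frequency $O(Z_1/X)$. When $\fa(z)=\fa$ is fixed, $z$ modulo $q$ is a function of $z^\circ$ modulo $q$. So for $z\in X\Omega$ with $\fa(z)=\fa$, the quantity $|N(z/X)|W^\sharp(z)$ is the value at $(z^\circ,z)$ of a smooth function $W_\fa$ on $\G$. It satisfies $\varphi_0^XW_\fa=W_\fa$.

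Let $w_\chi(\fa)$ be the Fourier coefficients of $W_\fa$. They vanish unless $q(\chi)\le Y$. Repeated integration by parts on $\T$ gives $\sum_{\chi\notin\CX(Y)}|w_\chi(\fa)|\ll Y^{-10}$. Thus
\begin{equation}\label{E:expand}
W^\sharp(z)=\varphi_1(z/X)\Bigl(\sum_{\chi\in\CX(Y)}w_\chi(\fa(z))\chi(z)+O(Y^{-10})\Bigr).
\end{equation}
Let $F'(z)$ equal $\nu(z)F(z)$ if $\fa(z)$ is small, and $0$ otherwise. By \eqref{E:TK}, \eqref{E:sharp} and \eqref{E:expand},
\begin{equation}\label{E:FW}
\langle F,W\rangle=\langle F',W^\sharp\rangle+o(1)=X^{-2}\sum_{\chi\in\CX(Y)}\sum_\fa m_\fa\theta_\chi(\fa)\ov{w_\chi(\fa)}+o(1).
\end{equation}

\smallskip
\noindent\emph{Step 3: comparison with $M$.}
Put
\[
\Xi:=\max_{\chi\in\CX(Y)}X^{-2}\sum_{\fa\text{ small}}m_\fa|w_\chi(\fa)| .
\]
Let $\chi\in\CX(Y)$, and let $|\theta|\le1$ be supported on small ideals. Apply \eqref{E:sharp} and \eqref{E:expand} to $g=\nu\chi\,\theta(\fa(\cdot))$. Up to $o(1)$, we find that $\langle g,W\rangle$ equals
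\[
X^{-2}\sum_\fa m_\fa\theta(\fa)\sum_{\chi'\in\CX(Y)}\ov{w_{\chi'}(\fa)}\Bigl(\int_\G\varphi_0^X\chi\ov{\chi'}+\epsilon_{\chi\ov{\chi'}}(\fa)\Bigr).
\]
Since $\varphi_0^XW_\fa=W_\fa$, the integrals contribute $\ov{w_\chi(\fa)}+O(Y^{-10})$ to the inner sum. Lemma~\ref{L:coef} bounds the other terms. Hence
\begin{equation}\label{E:test}
\langle g,W\rangle=X^{-2}\sum_\fa m_\fa\theta(\fa)\ov{w_\chi(\fa)}+o(1+\Xi).
\end{equation}
The left side is $O(1)$ by \eqref{E:TK}. Choosing $\chi$ and $\theta$ so that the main term equals $\Xi$, we deduce that $\Xi\ll1$.

Now apply \eqref{E:test} to each $\theta_\chi/\sup|\theta_\chi|$, and sum using part (1). This shows that $\langle\nu M,W\rangle$ equals the right side of \eqref{E:FW}, up to $o(1)$. Finally, $M$ is bounded, so \eqref{E:TK} gives $\langle\nu M,W\rangle=\langle M,W\rangle+o(1)$. \qed

\section{Correlations of aperiodic functions}\label{S:aper}
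In this section we prove Proposition~\ref{P:aper}.

\subsection{Reduction to characters}
Absorb the factor $f(R(s))$ into $\beta$. By Lemma~\ref{L:basic}(2), and since $Q$ is large, there are real $\varphi^{(j)}\in C_c^\infty(K_{j,\infty}^*)$, depending only on $P_1,P_2,V$, such that $\varphi^{(1)}_X(x+\xi_1)\varphi^{(2)}_X(x+\xi_2)=V(x/X)$ for all $x$. So we have to bound $\Lambda(\varphi^{(1)}_XF_1,\varphi^{(2)}_XF_2)$.

Let $M_j$ be given by Theorem~\ref{T:model}. Apply Proposition~\ref{P:minor} to the pair $\varphi_X^{(j)}F_j$ and to the pair $\varphi_X^{(j)}M_j$. With Theorem~\ref{T:model}(1) and (2), this gives
\[
\bigl|\Lambda(\varphi^{(1)}_XF_1,\varphi^{(2)}_XF_2)-\Lambda(\varphi^{(1)}_XM_1,\varphi^{(2)}_XM_2)\bigr|\le Ck^{-1/2}+o(1),
\]
where $C$ depends only on $P_1,P_2,V$. It remains to show that the second correlation is $o(1)$. For characters $\chi_j\in\CX(Y)$ of the two fields and bounded functions $\theta_j$, put
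\[
\mathcal C:=\E_x\ \theta_1(\fa(z_1))\chi_1(z_1)\,\ov{\theta_2(\fa(z_2))\chi_2(z_2)} .
\]
This is a function of $(\xi_1,\xi_2)$. By Theorem~\ref{T:model}(1), it suffices to prove the following lemma.

\begin{lemma}\label{L:char}
We have $\E|\mathcal C|=o(1)$ in each of the following situations.
\begin{enumerate}
\item Along a sequence of values of $B$, we have $|\theta_j|\le1$, and the largest of the moduli and frequencies of $\chi_1,\chi_2$ tends to infinity.
\item The characters are fixed, $\theta_j=\theta_{\chi_j}$, and one of $F_1,F_2$ is aperiodic.
\end{enumerate}
\end{lemma}

\subsection{Independent local variables}
We first pass to the Kubilius model \cite{Ku}. Fix $\xi_1,\xi_2$ and let $g(x):=Nz_1Nz_2$. Consider independent variables $x_\infty$ and $x_p$, $p\le Y$, where $x_\infty/X$ has density $V$ and $x_p$ is uniform in $\Z_p$. They define $\fa(z_j)$ and $\chi_j(z_j)$ place by place. We claim that replacing $x$ by these variables changes $\mathcal C$ by $o(1)$, uniformly.

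Let $q:=6q(\chi_1)q(\chi_2)$. For each $p\le Y$ that divides $qg(x_p)$, record $x_p$ modulo $p^{1+v_p(qg(x_p))}$. Let $n$ be the product of these moduli. The record determines $\fa(z_j)$ and $z_j^\circ$ modulo $q$.

The integers with a given record form a residue class modulo $n$, sifted by the conditions $p\nmid g(x)$ for $p\le Y$, $p\nmid n$. Suppose that $n\le X^{1/10}$. By the fundamental lemma, every interval of length $X/Y^2$ contains $1+o(1)$ times the number of such integers that the model predicts. On such an interval, the real factors vary by $o(1)$. As in \eqref{E:val}, the mean of $\log n$ is $O(\log Y)$. So the records with $n>X^{1/10}$ have probability $o(1)$, and the claim follows. From now on we work in the model.

\subsection{Proof of Lemma~\ref{L:char}(1)}
After passing to a subsequence, one of the three cases below occurs, at a place $v$. We fix all variables except $x_v$, which we call $x$. The factors $\theta_j$ then depend only on the valuations of $z_1,z_2$ above $v$.

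For $v=p$, let $e$ be the larger exponent of $p$ in the two moduli. If $e\ge2$, there are $c_j\in K_j\otimes\Q_p$ such that the $p$-components of the characters satisfy
\[
\chi_j(1+w)=\psi_p(\Tr c_jw)\quad\text{for }w\in p^{\lceil e/2\rceil}\CO_j\otimes\Z_p,\qquad\max_j|c_j|\asymp p^e.
\]
Here $\psi_p$ is the standard character of $\Q_p$. For $v=\infty$, let $c_j$ be as in the definition of the frequency. Put
\[
\CD(x):=\Tr(c_1/z_1)-\Tr(c_2/z_2).
\]
When $g$ is separable, the polynomial $g\CD$, of degree at most $3$, depends linearly and injectively on $(c_1,c_2)$.

\smallskip
\noindent\emph{Case 1: $v=p\to\infty$ and $e\ge1$.}
By \eqref{E:sep} and Lemma~\ref{L:basic}(4), we may assume that $g$ is separable modulo $p$. Discard its at most four roots modulo $p$. The factors $\theta_j$ are then constant. If $e=1$, the integrand is a non-trivial character of $(\mathbb F_p[t]/g)^*$ evaluated at $x-t$, and Weil's bound gives $O(p^{-1/2})$. If $e\ge2$, then $p^eg\CD$ is a non-zero polynomial modulo $p$. Away from its roots, the integral over $x+p^{e-1}\Z_p$ vanishes. So the total is $O(1/p)$.

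\smallskip
\noindent\emph{Case 2: $v=p$ is fixed and $e\to\infty$.}
At the cost of an arbitrarily small error, we may assume that $v_p(yy')\le C'$ and discard the $x$ with $v_p(g(x))>C'$, where $C'$ is a large constant. Then $(\xi_1,\xi_2)$ lies in a compact set on which $g$ is separable. So the largest coefficient of $p^eg\CD$ is bounded below. Hence $|\CD(x)|_p\ge p^{3e/4}$ outside a set of measure $o(1)$. Let $x$ be such a point. For $w\in p^{\lceil e/2\rceil+C'}\Z_p$, the integrand at $x+w$ is a constant times $\psi_p(w\CD(x))$. So its integral over this ball vanishes.

\smallskip
\noindent\emph{Case 3: $v=\infty$ and $\max|c_j|\to\infty$.}
Rescale $x$ and $\xi_j$ by $X$. By Lemma~\ref{L:basic}(2), the pair $(\xi_1,\xi_2)$ lies in a compact set on which $g$ is separable and has no zero in $[1,2]$. The phase of the integrand has derivative $\CD$. Outside a set of measure $o(1)$, the interval $[1,2]$ splits into $O(1)$ intervals on which $\CD$ is monotone and $|\CD|\ge\max|c_j|^{1/2}$. Integration by parts gives the bound $o(1)$. \qed

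\subsection{Proof of Lemma~\ref{L:char}(2)}
Let $L$ be large. Condition on $x_\infty$ and on $x_p$ for $p\le L$. This fixes $\chi_j(z_j)$ and the part $\fa_j$ of $\fa(z_j)$ that lies above the primes $p\le L$. Let $\fb_j$ be the remaining part. We compare $(\fb_1,\fb_2)$ with a pair of independent ideals, whose laws are $\delta_Y/(\delta_LN\fb)$ in the respective fields.

Let $L<p\le Y$. If $p\nmid yy'$, then $g$ is separable modulo $p$. Under both laws, each degree one prime above $p$, of either field, occurs alone and to the first power with probability $1/p+O(p^{-2})$. All other non-trivial outcomes at $p$ have total probability $O(p^{-2})$. If $p\mid yy'$, a non-trivial outcome has probability $O(1/p)$. So the two laws differ in total variation by
\[
O\Bigl(\frac1L+\sum_{p>L,\ p\mid yy'}\frac1p\Bigr).
\]
Under the product law, the mean of $\theta_1(\fa_1\fb_1)\ov{\theta_2(\fa_2\fb_2)}$ factorizes. By Theorem~\ref{T:model}(3), it is $o(1)$ for fixed $\fa_1,\fa_2$. These ideals are tight, by the argument for \eqref{E:val}. So \eqref{E:generic} gives $\E|\mathcal C|\ll L^{-1/4}+o(1)$, and we let $L\to\infty$. This completes the proofs of Lemma~\ref{L:char} and Proposition~\ref{P:aper}. \qed

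\section{Concentration of pretentious functions}\label{S:pret}
In this section we prove Proposition~\ref{P:pret}. We assume that neither $F_1$ nor $F_2$ is aperiodic.

\subsection{The local characters}
\begin{lemma}\label{L:eta}
There is a unitary id\`ele class character $\eta=\prod_v\eta_v$ of $\Q$ such that the sum of $|f(p)-\eta_p(p)|^2/p$, over the primes that split in $K_1$ or in $K_2$, converges.
\end{lemma}

\begin{proof}
Extend $F_j$ to ideals by $F_j(\fa):=f(N\fa)$. We first show that
\[
\sum_\fp\frac{|F_j(\fp)-\chi_j(\fp)|^2}{N\fp}<\infty
\]
for some unitary Hecke character $\chi_j$ of $K_j$. If not, Hal\'asz's theorem shows that $F_j\chi$ has mean zero for every such character $\chi$.

Consider then a sum in the definition of aperiodicity. Sort the $z$ according to the part $\mathfrak d$ of $(z)$ that lies above $q$. Those with $N\mathfrak d$ large contribute little. For fixed $\mathfrak d$, the sum has the form $\sum_\fb F_j(\mathfrak d\fb)\Psi_X(\fb)$, over ideals coprime to $q$. Here $\Psi_X$ is a translate of a fixed function, continuous and of compact support, on the id\`ele class group modulo the congruence subgroup of level $q$. That group is the product of $\R$ and a compact group. So $\Psi_X$ is uniformly approximated by fixed finite sets of functions $\chi(\fb)\varphi'(N\fb/X^2)$, with bounded coefficients and $\varphi'\in C_c(0,\infty)$. Hence $F_j$ is aperiodic, a contradiction.

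A unitary Hecke character $\chi$ with $\sum_\fp|1-\chi(\fp)|^2/N\fp<\infty$ is trivial, since its $L$-function is unbounded near $1$. As $F_j$ is Galois invariant, so is $\chi_j$. By Hilbert's Theorem~90 for id\`ele classes, $\chi_j=\eta_j\circ N$ for an id\`ele class character $\eta_j$ of $\Q$. By the same remark, $\eta_1/\eta_2$ is trivial on norms from $K_1K_2$. By class field theory, it lies in the group generated by the quadratic characters of $K_1$ and $K_2$. We may multiply $\eta_j$ by the character of $K_j$ without changing $\chi_j$. So we can arrange that $\eta_1=\eta_2$.
\end{proof}

Define $f_p(w):=f(p)^{v_p(w)}\ov{\eta_p(w)}$ and $f_\infty:=\ov{\eta_\infty}$. Then $f=\prod_vf_v$ on $\Q^*$. For large $p$ we have $f_p(w)=\e(t_pv_p(w))$ with $|t_p|\le1/2$, and $\sum t_p^2/p$ converges over the primes in Lemma~\ref{L:eta}. Recall that
\[
r=a_0N\lambda_1\cdot\frac{N\tau\cdot Nz_1}{P_2(s)\cdot Nz_2}.
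\]
Let $n$ now denote one of $N\tau$, $P_2(s)$, $Nz_1$, $Nz_2$. Put $X_n:=T$ in the first two cases and $X_n:=X$ in the last two. Then $|n|\le X_n^{2+o(1)}$. Proposition~\ref{P:pret} follows from the next lemma, on putting $\prod_{p>L}f_p(N\lambda_1)$ into $\zeta_L$.

\begin{lemma}\label{L:conc}
There are real numbers $A_{L,B}$ such that $\sum_{p>L}t_pv_p(n)-A_{L,B}$ tends to $0$ in probability, as first $B\to\infty$ and then $L\to\infty$.
\end{lemma}

\subsection{Large prime factors}
\begin{lemma}\label{L:large}
Let $\CQ$ be a set of primes with $\sum_{p\in\CQ}1/p<\infty$, and let $\ve>0$. With probability $1-o(1)$, the number $n$ has no prime factor in $\CQ\cap(X_n^{1/10},X_n^{2-\ve}]$.
\end{lemma}

\begin{proof}
Let $n=N\tau$ or $n=P_2(\tau\lambda_1)$. Outside an event of probability $O(1/d_0)$, the element $\tau$ is a primitive vector times an integer $d\le d_0$. The primes in question do not divide $N\lambda_1$. So $p\mid n$ forces this primitive vector to lie in one of at most two lattices of index $p$. Such a lattice has $O(1+T^2/p)$ primitive vectors of length $O(T)$. The probability is therefore $\ll1/d_0+d_0\sum_{p\in\CQ,\,p>T^{1/10}}1/p$. Let $B\to\infty$ and then $d_0\to\infty$.

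Now let $n=Nz_j$. We write $n=x^2-Dy^2$, renaming the variables if $j=2$. Given $y$, the law of $x$ is majorized by $V_1(x/X)/X$ for a fixed $V_1\in C_c^\infty(\R)$. The law $\varrho$ of $y$ is supported on $0<|y|\ll X$, and $\varrho\le X^{-1+o(1)}$.

The primes dividing $y$ contribute $o(1)$. For the others, $p\mid n$ means that $x\equiv\nu y\pmod p$ for some $\nu$ with $\nu^2\equiv D$. By Poisson summation, their contribution is at most
\[
\sum_p\frac1p\sum_{\nu^2\equiv D\ (p)}\ \sum_{i\in\Z}\widehat V_1(iX/p)\sum_y\varrho(y)\e(i\nu y/p).
\]
The terms with $i=0$ give $o(1)$. For $p\in[U,2U]$, we may truncate the rest to $0<|i|\le UX^{\ve/4-1}$. We separate $i$ from $p$ by writing
\[
\widehat V_1(iX/p)=\frac pU\int V_1(pt/U)\,\e(-tiX/U)\,dt .
\]
For each $t$, group the terms according to the value of $iy$. This gives sequences of length $O(UX^{\ve/4})$. By the divisor bound, their squared $\ell^2$ norms are at most $UX^{\ve/4-2+o(1)}$. By the Cauchy--Schwarz inequality and \eqref{E:BBDT}, this dyadic range contributes at most $U^{1/2}X^{\ve/4-1+o(1)}\le X^{-\ve/4+o(1)}$.
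\end{proof}

\subsection{Proof of Lemma~\ref{L:conc}}
Let $K=K_1$ if $n$ is $N\tau$ or $Nz_1$, and let $K=K_2$ otherwise. In the first two cases, condition on (a)--(d), and call the primes dividing $N\lambda_1$ \emph{exceptional}. In the last two, condition on (a)--(f), and call the primes dividing $yy'$ exceptional. Then $n$ is a quadratic polynomial in $\tau$ or in $x$.

This polynomial is non-zero modulo every large prime. For $P_2(\tau\lambda_1)$, this holds because $P_2$ is non-degenerate and coprime to $P_1$ modulo such primes, while $\lambda_1$ has no rational prime factor by (E2). So an exceptional prime $p>L$ divides $n$ with probability $\ll1/p+1/X_n$. There are $O(\log X_n)$ exceptional primes, and they all divide $yy'$. By \eqref{E:generic}, we may discard the event that one of them, larger than $L$, divides $n$.

A non-exceptional prime that is inert in $K$ can divide $n$ only in the first two cases, and only by dividing $\tau$. Also, $\PP(p^2\mid n)\ll p^{-2}$ for non-exceptional $p\le X_n^{1/10}$. For $p>L$, these events have total probability $O(1/L)$, and we discard them too.

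A non-exceptional prime $p\le X_n^{1/10}$ that splits in $K$ divides $n$ with probability $2/p+O(p^{-2})$. These events are pairwise independent up to errors $O(X_n^{-1/2})$. Put
\[
A_{L,B}:=2\sum_{\substack{L<p\le X_n^{1/10}\\ p\text{ splits in }K}}\frac{t_p}p .
\]
By \eqref{E:generic}, the exceptional primes make a negligible contribution to this sum. The variance of $\sum t_p\one_{p\mid n}$, taken over the non-exceptional primes in it, is $\ll\sum_{p>L,\ p\text{ splits in }K}t_p^2/p+o(1)$. So Chebyshev's inequality gives the assertion for the primes up to $X_n^{1/10}$.

The number $n$ has $O(1)$ larger prime factors, counted with multiplicity. Fix a small $\ve>0$. Those with $|t_p|\le\ve$ contribute $O(\ve)$. The split primes with $|t_p|>\ve$ have a convergent sum of reciprocals. By Lemma~\ref{L:large}, with probability $1-o(1)$ none of them up to $X_n^{2-\ve}$ is among these factors. Finally, if $n$ has a prime factor above $X_n^{2-\ve}$, then it has none in $(X_n^{2\ve},X_n^{1/10}]$. By Chebyshev's inequality again, this has probability $O(1/\log(1/\ve))+o(1)$. Letting $\ve\to0$ completes the proof. \qed

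\appendix
\section{Conics and local obstructions}\label{A:conic}
We deduce Theorem~\ref{T:main}. Let $\mathcal C$ be the smooth conic $P=0$. Since $c\ne0$, the function $x/y$ is a morphism $\mathcal C\to\PP^1$ of degree $2$. Its fibers over $\infty$, $0$ and $1$ are given by $P(1,0,z)=0$, $P(0,1,z)=0$ and $P(1,1,z)=0$. These equations have discriminants $\Delta_1$, $\Delta_2$ and $\Delta_3$. So $x/y$ takes one of the values $0,1,\infty$ on $\mathcal C(\Q_v)$ if and only if some $\Delta_i$ is a square in $\Q_v$.

\smallskip
\noindent$(2)\Rightarrow(1)$. Some color class has positive upper multiplicative density.

\smallskip
\noindent$(1)\Rightarrow(3)$. Suppose that (3) fails at $p$. Then $x/y$ maps $\mathcal C(\Q_p)$ to a compact subset of $\Q_p^*\setminus\{1\}$. For large $j$, this subset misses the finite index subgroup $p^{j\Z}(1+p^j\Z_p)$. Color $\N$ by the cosets of that subgroup. Then no solution has $x,y$ of the same color.

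\smallskip
\noindent$(3)\Rightarrow(2)$. If all $\Delta_i$ were negative, none would be a square modulo a prime $p\equiv-1\pmod{8|\Delta_1\Delta_2\Delta_3|}$. So the condition in (3) also holds at the real place. Thus $\mathcal C$ has points over every $\Q_v$, and $\mathcal C\cong\PP^1$ over $\Q$ by the Hasse--Minkowski theorem. Under this isomorphism $x/y=P_1/P_2$, for coprime binary quadratic forms $P_1,P_2$. Their discriminants are non-zero because $\Delta_1\Delta_2\ne0$. It suffices to find, in a given set of positive upper multiplicative density, distinct $x,y$ such that $x/y$ is a value of $P_1/P_2$. The corresponding $z$ is rational with $cz\in\Z$, so we apply this to the set of $n$ with $|c|n$ in the given set, which has the same density.

If one of the two forms is reducible, such $x,y$ exist by the theorem of Frantzikinakis, Klurman and Moreira \cite[Theorem~1.12 and its footnote]{FKM2}. For diagonal $P$, this case is \cite[Theorem~1.9]{FKM2}.

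If both forms are irreducible, we use the multiplicative correspondence principle \cite{Be}. It gives an action of $\Q^+$ and a set $A$ of positive measure with the following property: whenever $\mu(A\cap T_r^{-1}A)>0$, the given set contains $x,y$ with $x/y=r$. Theorem~\ref{T:rec} provides such an $r\ne1$ among the values of $P_1/P_2$. \qed

\end{document}
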